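\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\UU}{\mathcal{U}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Generic dispersing billiards]{Generic dispersing billiards have simple Lyapunov spectrum}
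\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, a $C^\infty$-generic Sinai billiard with finite horizon has simple Lyapunov spectrum at Liouville-almost every point. The same holds for all Gibbs measures of a generic open billiard, and for all H\"older equilibrium states of the geodesic flow of a generic negatively curved metric. No pinching or fiber bunching is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a point particle that moves among strictly convex scatterers in dimension $d+1$ and reflects elastically off them. The motion is recorded by the billiard map $f$, which takes one collision to the next and acts on a phase space $M$ of dimension $2d$. A periodic array of scatterers gives the Sinai billiard, or periodic Lorentz gas. We show that small changes in the curvature of the scatterers make all the expansion rates of $f$ different.

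At almost every point $x$ of $M$, the Oseledets theorem provides a splitting $T_xM=\bigoplus_iE^i_x$ and distinct numbers $\lambda_i(x)$, the Lyapunov exponents, such that
$$
\lim_{n\to\pm\infty}\frac1n\log|Df^n(x)\,u|=\lambda_i(x),\qquad u\in E^i_x\setminus\{0\}.
$$
The spectrum is \emph{simple} if every $E^i_x$ is a line. For dispersing billiards the exponents are nonzero and come in opposite pairs. So simplicity is automatic when $d=1$, and in general it means that there are $d$ distinct positive exponents.

Tables are topologized as embeddings of the boundaries of their scatterers (section~\ref{sec:tables}). The following is our main result.

\begin{theorem}\label{thm:main}
For every $d\geq1$ there is a $C^\infty$-residual set of finite horizon Sinai tables in dimension $d+1$ whose billiard maps have simple Lyapunov spectrum at Liouville-almost every point.
\end{theorem}

The exponents of the billiard flow are zero and those of the map divided by the mean free time. This gives the next statement.

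\begin{corollary}
The billiard flow of a generic finite horizon Sinai table in dimension $d+1$ has $2d+1$ distinct Lyapunov exponents almost everywhere.
\end{corollary}

The proof applies to two other classical systems. In both, a single residual set works for all the measures at once.

\begin{theorem}\label{thm:open}
There is a $C^\infty$-residual set of open tables without eclipse in $\Rr^{d+1}$ for which every Gibbs measure of a H\"older potential on the trapped set has simple Lyapunov spectrum.
\end{theorem}

\begin{theorem}\label{thm:geo}
On any closed manifold there is a $C^\infty$-residual subset of the negatively curved metrics for which every equilibrium state of a H\"older potential for the geodesic flow has simple Lyapunov spectrum. This includes the Liouville and Bowen--Margulis measures.
\end{theorem}

Criteria for simplicity go back to the work of Guivarc'h and Raugi~\cite{GR} and of Goldsheid and Margulis~\cite{GM} on random matrices. They were extended to cocycles over hyperbolic maps by Bonatti and Viana~\cite{BV} and by Avila and Viana~\cite{AV1}, and to nonuniformly hyperbolic bases in~\cite{BPV}. These extensions rely on holonomies, which are supplied by \emph{fiber bunching}: the cocycle must be close to conformal, compared with the hyperbolicity of the base. For geodesic flows, Mitsutani~\cite{Mi} obtained generic simplicity in this way under $1/4$-pinching of the curvature. Without bunching, Viana~\cite{V} proved that the largest and smallest exponents of a typical cocycle differ.

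Sinai billiards with $d\geq2$ are far from bunched, since a nearly grazing collision stretches a single direction by an unbounded factor. The exponents of the three-dimensional random Lorentz gas have been studied by kinetic theory and numerically~\cite{LBD,DP}. The closest rigorous results known to us are due to Al Dowais and Stoyanov~\cite{AS1,AS2}, who separate the top exponents for particular classes of open billiards. We know of no earlier proof of simplicity for the Liouville measure of a Sinai billiard with $d\geq2$. Our theorems give residual sets. We do not claim that these sets are open, and we do not decide the question for a prescribed table, such as an array of balls.

The proof has two halves. They are stated precisely as Theorems~\ref{thm:criterion} and~\ref{thm:generic}.

\begin{theorem}\label{thm:A}
If a hyperbolic measure with product structure has a multiple exponent, then there are a periodic orbit and a cluster of its eigenvalues such that a large family of homoclinic loops acts on the corresponding projective space and preserves a probability measure.
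\end{theorem}

\begin{theorem}\label{thm:B}
For a generic table, no sequence of homoclinic loops with separated reflection points preserves such a measure.
\end{theorem}

The first theorem needs no bunching because the cocycle on a single Oseledets space is nearly conformal in Lyapunov charts, whatever happens on the other spaces. The second rests on the idea behind the Franks' lemma for billiards of Bessa, Del Magno, Lopes Dias, Gaiv\~ao and Torres~\cite{BDLGT}. One changes the second fundamental form at a reflection point without moving the orbit, and the derivative along the orbit is multiplied by a prescribed shear. In~\cite{BDLGT}, extending Donnay~\cite{Do}, this also makes heteroclinic intersections transverse inside convex bodies. Here we use shears of rank one to twist the dynamics \emph{within} the unstable bundle.

Several other ingredients are borrowed. The invariance principle is Ledrappier's~\cite{L,AV2}. The plan of transporting it from a nonuniformly hyperbolic measure to periodic orbits, and then breaking it along many homoclinic orbits, is Viana's~\cite{V}. Holonomies on the successive quotients of the Oseledets filtration appear in the work of Eskin and Mirzakhani~\cite{EM}. Coding by countably many Lyapunov charts follows Sarig~\cite{Sa}.

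Section~\ref{sec:billiard} describes the billiard map, its derivative and its invariant measures. Section~\ref{sec:charts} defines charts, holonomies and loops. In section~\ref{sec:proof} we deduce Theorems~\ref{thm:main} and~\ref{thm:open} from the precise forms of Theorems~\ref{thm:A} and~\ref{thm:B}, which are proved in sections~\ref{sec:criterion} and~\ref{sec:perturb}. Geodesic flows are treated in section~\ref{sec:geo}.

\section{Billiard map}\label{sec:billiard}

\subsection{Dispersing tables}\label{sec:tables}

Let $S$ be a finite disjoint union of $d$-spheres. We consider smooth embeddings $\phi\colon S\to\Rr^{d+1}$ such that the images of the spheres bound disjoint convex bodies, the \emph{scatterers}, with positive definite second fundamental form.
\begin{itemize}
\item $\phi$ is a \emph{finite horizon Sinai table} if the $\Zz^{d+1}$-translates of these bodies, which also count as scatterers, are pairwise disjoint, and every sufficiently long segment meets the interior of a scatterer. See~\cite{Es} for an explicit example with $d=2$.
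\item $\phi$ is an \emph{open table without eclipse} if there are at least three scatterers and none meets the convex hull of two others.
\end{itemize}
We write $\BB$ for either class. It is open in $C^\infty(S,\Rr^{d+1})$, hence a Baire space.

Let $N(s)$ be the unit normal at $\phi(s)$ pointing out of the scatterer. The phase space is
$$
M=\{(s,v)\in S\times S^d\colon \cos\theta:=\langle v,N(s)\rangle>0\},
$$
an open subset of the fixed compact manifold $\hat M=S\times S^d$. We call $\pi_1(s,v)=s$ the \emph{reflection point}. The billiard map $f=f_\phi$ sends $(s,v)$ to the reflection point and outgoing velocity of the next collision. It is defined when the first contact of the ray with a scatterer is transverse, and it is a diffeomorphism between open subsets of $M$. On compact subsets of its domain it depends continuously on $\phi$ in the $C^2$ topology. A point is \emph{regular} if all its iterates are defined.

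\subsection{The derivative of the billiard map}

The Jacobi coordinates of a tangent vector $(\delta s,\delta v)$ at $x=(s,v)$ are $(J,J')\in v^\perp\times v^\perp$, where $J'=\delta v$ and $J$ is the orthogonal projection of $\delta q=D\phi\,\delta s$. Thus $\cos\theta\,|\delta q|\leq|J|\leq|\delta q|$. Vectors with $J=0$ are \emph{vertical}. In these coordinates
\begin{equation}\label{eq:Df}
Df(x)=\begin{bmatrix}I&0\\K(fx)&I\end{bmatrix}
\begin{bmatrix}\mathsf R&0\\0&\mathsf R\end{bmatrix}
\begin{bmatrix}I&\tau I\\0&I\end{bmatrix},
\qquad K=2\cos\theta\,P^*\,\mathrm{II}\,P .
\end{equation}
Here $\tau$ is the flight time, $\mathsf R$ is the reflection at the next collision, $\mathrm{II}$ is the shape operator of the scatterer, and $P$ projects $v^\perp$ along $v$ to its tangent plane. See~\cite[Section~2]{BDLGT}, where the curvature has the opposite sign. If $\kappa>0$ is the least principal curvature, then $K\geq2\kappa\cos\theta$.

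\begin{lemma}\label{lem:mono}
There is $c_\phi>0$ with the following property. Let $x$ be regular, and let $u\neq0$ be a tangent vector at $x$ with $Df^{-n}u\to0$ as $n\to\infty$. Then $\langle J,J'\rangle>0$, so $u$ is not vertical, and the components $\delta q_n$ of $Df^nu$ satisfy
$$
|\delta q_n|\geq c_\phi\,n\cos^2\theta(x)\,|\delta q_0|,\qquad n\geq1 .
$$
If instead $Df^nu\to0$, then $\langle J,J'\rangle<0$ and the same bound holds for $\delta q_{-n}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:Df}, $\langle J,J'\rangle$ increases by $\tau|J'|^2$ in a flight and by $\langle KJ,J\rangle$ at a collision. It tends to zero in the past, so it is nonnegative at all times. It is positive at $x$, since otherwise $J'$ and $J$ would both vanish. The function $t\mapsto|J(t)|$ is convex along flights, and its slope can only increase at collisions. Just after $x$ the slope is at least $2\kappa\cos\theta(x)|J(0)|$. The bound follows with $c_\phi=2\kappa\min\tau$. The last claim is the same argument with time reversed.
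\end{proof}

\subsection{Perturbing the table}

The next lemma is the basic perturbation of~\cite{BDLGT}, in the case of rank one. For $\eta\in v^\perp$ put
\begin{equation}\label{eq:Y}
Y_\eta(J,J')=(0,\langle J,\eta\rangle\,\eta).
\end{equation}

\begin{lemma}\label{lem:shear}
Let $x=(s,v)\in M$, let $\eta\in v^\perp$, and let $U$ be a neighbourhood of $s$. There is a smooth family $\phi_t$ with $\phi_0=\phi$, equal to $\phi$ outside $U$ and with the same $1$-jet at $s$, along which $K(x)$ becomes $K(x)+t\langle\cdot,\eta\rangle\eta$.
\end{lemma}

\begin{proof}
Take $\phi_t=\phi+t\,h\,N(s)$, where $h$ is supported in $U$, $h(s)=0$ and $Dh(s)=0$. The second fundamental form at $s$ changes by $-tD^2h(s)$. Since $P$ is invertible, a suitable Hessian gives the result.
\end{proof}

Suppose an orbit meets $\pi_1^{-1}(U)$ only at $x$, and $t$ is small. Then the orbit is unchanged, $Df(f^{-1}x)$ is multiplied on the left by $I+tY_\eta$, and the derivative at its other points is unchanged.

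\subsection{Invariant measures}

For a regular point $x$, let $W^s(x)$ be the set of regular $y$ such that $\dist(f^nx,f^ny)$ tends to zero exponentially as $n\to+\infty$. Define $W^u(x)$ with $n\to-\infty$. We use the following conditions on an ergodic probability measure $\mu$.
\begin{enumerate}
\item[(H1)] There is a function $0<\rho\leq1$ with $\log\rho\in L^1(\mu)$ such that, for almost every $x$, the maps $f^{\pm1}$ are defined on the ball of radius $\rho(x)$ about $x$, with first and second derivatives bounded by $1/\rho(x)$.
\item[(H2)] There are $d$ positive and $d$ negative exponents, counted with multiplicity.
\item[(H3)] For every $\mu$-null set $\mathcal N$ and $\mu\times\mu$-almost every $(x,x')$, the set $W^u(x)\cap W^s(x')$ is disjoint from $\mathcal N$.
\item[(H4)] Every fiber of $\pi_1$ is null. Moreover, there is $c_1>0$ such that, for every $n_0$, the points $x$ with $\cos\theta(x)>c_1$ and $\pi_1f^nx\neq\pi_1x$ for $0<|n|\leq n_0$ form a set of positive measure.
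\end{enumerate}

For a Sinai table we rely on these standard facts~\cite{KS,SC,BCST}. The exponents of the Liouville measure are nonzero almost everywhere. Almost every point has stable and unstable manifolds, and these form absolutely continuous laminations. There are at most countably many ergodic components, each of positive measure. For an open table without eclipse, the trapped set is compact, uniformly hyperbolic, and conjugate by itineraries to the shift in which consecutive symbols differ~\cite{PS}. For Gibbs measures see~\cite{Bo}.

\begin{lemma}\label{lem:measures}
Conditions \textup{(H1)--(H4)} hold for each ergodic component of the Liouville measure of a finite horizon Sinai table, and for each Gibbs measure of an open table without eclipse.
\end{lemma}

\begin{proof}
In both cases (H2) follows from hyperbolicity, since $f$ is symplectic.

\emph{Sinai tables.} Let $\rho_0(x)$ be the least of the values of $\cos\theta$ at $x$ and $f^{\pm1}x$ and of the distances from the two flights adjacent to $x$ to the other scatterers. The set $\{\rho_0<t\}$ has measure $O(t)$, because the horizon is finite and the lines that miss a given scatterer by less than $t$ have measure $O(t)$. By the implicit function theorem, (H1) holds with $\rho$ a small multiple of a large power of $\rho_0$.

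Let $\mathcal N$ be null for the component $\mu$. By absolute continuity and Hopf's argument, $\mathcal N\cap W^u(x)$ has zero volume in $W^u(x)$ for $\mu$-almost every $x$. Stable and unstable manifolds meet transversally, by Lemma~\ref{lem:mono}. So absolute continuity shows that, for such $x$, the manifold $W^s(x')$ misses $\mathcal N\cap W^u(x)$ for almost every $x'$. Fubini's theorem gives (H3).

A nonzero vertical vector has $\langle J,J'\rangle>0$ at all later collisions. Hence $v\mapsto\pi_1f^n(s,v)$ is a local diffeomorphism where it is defined, for $n\geq1$. So $\{\pi_1f^nx=\pi_1x\}$ is null, and (H4) follows.

\emph{Open tables.} Condition (H1) holds with constant $\rho$. The itinerary of a point of $W^u(x)\cap W^s(x')$ consists of a left tail of that of $x$, a finite word, and a right tail of that of $x'$. For fixed cutting times and a fixed word, this splicing sends $\mu\times\mu$ to a measure bounded by a multiple of $\mu$, by the Gibbs inequalities. This proves (H3).

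A fiber of $\pi_1$ meets each local unstable manifold in a discrete set, by Lemma~\ref{lem:mono}. The conditional measures of $\mu$ on these manifolds have no atoms, so the fiber is null. Finally, $\cos\theta$ is bounded below on the trapped set. The cylinder in which the third scatterer is hit at time $0$, and the first two alternate at the times $0<|n|\leq n_0$, has positive measure. This proves (H4).
\end{proof}

\section{Charts and holonomies}\label{sec:charts}

In this section $f$ is any smooth diffeomorphism between open subsets of a compact $2d$-manifold $\hat M$. We embed $\hat M$ in a Euclidean space, so that tangent vectors at different points can be subtracted.

\subsection{Some linear algebra}

A \emph{type} consists of positive rational numbers $\chi,\delta,R$ with $\chi>21\delta$, and a splitting into coordinate subspaces
$$
\Rr^{2d}=V^+\oplus V\oplus V^0\oplus V^s,\qquad\dim V^s=d .
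$$
The spaces $V^+$ and $V^0$ may be trivial. We use the maximum of the Euclidean norms of the four components, and write $\Bb$ for the closed unit ball. A \emph{model} is a matrix $L$ with $\|L^{\pm1}\|<R/2$ that preserves the four summands and multiplies the norms of vectors by factors lying in
$$
(e^{\chi+20\delta},\infty),\quad(e^{\chi-\delta},e^{\chi+\delta}),\quad(e^{20\delta},e^{\chi-20\delta}),\quad(0,e^{-20\delta})
$$
on $V^+$, $V$, $V^0$, $V^s$ respectively. There are countably many types. To each we attach a number $\varepsilon>0$ small enough for the next two lemmas. The constants $C$ in them depend only on the type.

A sequence of matrices $\bA=(A_n)_{n\in\Zz}$ is \emph{admissible} if each $A_n$ is $\varepsilon$-close to a model. A \emph{solution} is a sequence of vectors with $u_{n+1}=A_nu_n$.

\begin{lemma}\label{lem:linear}
An admissible sequence has an invariant splitting $E_n^+\oplus E_n\oplus E_n^-$, whose summands are graphs of small slope over $V^+$, $V$ and $V^0\oplus V^s$, with the following properties.
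\begin{enumerate}
\item $A_n$ multiplies norms by at least $e^{\chi+19\delta}$ on $E_n^+$, by at most $e^{\chi-19\delta}$ on $E_n^-$, and by a factor in $[e^{\chi-2\delta},e^{\chi+2\delta}]$ on $E_n$. The solutions that decay as $n\to+\infty$ form a $d$-dimensional subspace of $E^-$.
\item Identify $E_n$ with $V$ by projection, and let $B_n\in\GL(V)$ represent $A_n|E_n$. For two admissible sequences,
$$
\dist(E_n,E'_n)+\|B_n-B'_n\|\leq C\sum_je^{-16\delta|j-n|}\|A_j-A'_j\| .
$$
\item If $\|A_n-A_n'\|\leq e^{-19\delta n}$ for $n\geq0$, then the limit
$$
H^s=\lim_{n\to\infty}(B'_{n-1}\cdots B'_0)^{-1}B_{n-1}\cdots B_0
$$
exists uniformly, and $\|(H^s)^{\pm1}\|\leq C$. For $u\in E_0$, the vector $H^su$ is the only one in $E'_0$ whose solution differs from that of $u$ by $O(e^{(\chi-10\delta)n})$ as $n\to+\infty$.
\end{enumerate}
Likewise, if $\|A_n-A_n'\|\leq e^{-19\delta|n|}$ for $n<0$, there is a map $H^u$ for which the two solutions differ by $O(e^{-(\chi+10\delta)n})$ at time $-n$.
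\end{lemma}

\begin{proof}
Consider the graph transforms of $A_n$ on graphs of slope at most one over $V^+$ and over $V^+\oplus V$, and those of $A_n^{-1}$ on such graphs over $V^0\oplus V^s$ and over $V\oplus V^0\oplus V^s$. For small $\varepsilon$ they contract by a factor at most $e^{-16\delta}$, and they are Lipschitz in $A_n$. Their invariant sequences are $E^+$, $E^+\oplus E$, $E^-$ and $E\oplus E^-$. The same construction over $V^s$ gives the decaying solutions. This proves (1) and (2).

In (3), item (2) gives $\dist(E_n,E_n')+\|B_n-B_n'\|\leq Ce^{-16\delta n}$. Let $H_n$ be the expression under the limit. Then
\begin{equation}\label{eq:cauchy}
\|H_{n+1}-H_n\|\leq Ce^{4\delta n}\|B_n-B'_n\|\leq Ce^{-12\delta n}.
\end{equation}
So the limit exists, and exchanging the two sequences gives its inverse. The $V$-components of the two solutions differ by $B'_{n-1}\cdots B'_0(H_n-H^s)u$, which is $O(e^{(\chi-10\delta)n})$. The other components obey the same bound by (2). Uniqueness holds because nonzero solutions in $E'$ grow at least like $e^{(\chi-2\delta)n}$. The backward case is symmetric.
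\end{proof}

\subsection{Paths of charts}

For each type, consider the smooth embeddings $R\Bb\to\hat M$ whose first and second derivatives have norm less than one. Fix a countable $C^2$-dense family of them, and call its members \emph{charts}. A pair of charts $(\Phi,\Phi')$ is an \emph{edge} for $f$ if $f$ is defined on $\Phi(\Bb)$, maps it into the interior of $\Phi'(R\Bb)$, and
$$
\|\Phi'^{-1}f\Phi-L\|_{C^2(\Bb)}<\varepsilon\quad\text{for some model }L .
$$
For billiards this is an open condition on the table. A \emph{path} is a sequence of charts $\omega=(\omega_n)_{n\in\Zz}$ whose consecutive pairs are edges. We give the set $\Sigma$ of paths the product of the discrete topologies, and write $\sigma$ for the shift.

Put $F_n=\omega_{n+1}^{-1}f\omega_n$. An \emph{orbit along} $\omega$ is a sequence $v_n\in\Bb$ with $F_n(v_n)=v_{n+1}$. The next lemma is the Hadamard--Perron theorem for sequences of maps; see~\cite[Section~6.2]{KH}.

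\begin{lemma}\label{lem:shadow}
\begin{enumerate}
\item Each path has a unique two-sided orbit, and it satisfies $|v_n|<1/4$. This orbit depends continuously on the maps $F_n$, uniformly in $n$.
\item Two orbits along $\omega$ defined for $n_1\leq n\leq n_2$ satisfy
$$
|v_n-v_n'|\leq Ce^{-19\delta\min(n-n_1,\,n_2-n)}.
$$
\item The initial points of forward orbits form a Lipschitz graph $D(\omega)$ over the unit ball of $V^s$, which is continuous in $\omega$. On it, $|v_n-v_n'|\leq e^{-19\delta n}|v_0-v_0'|$, and orbits that start over the ball of radius $1/2$ stay in $\frac12\Bb$. The same holds for backward orbits, over $V^+\oplus V\oplus V^0$.
\end{enumerate}
\end{lemma}

The two-sided orbit defines a regular point $x_\omega=\omega_0(v_0)$, with $fx_\omega=x_{\sigma\omega}$. It also defines an admissible sequence $\bA(\omega)=(DF_n(v_n))$. We write $E(\omega)=E_0$ and $B(\omega)=B_0$, and $B^l(\omega)$ for the iterates of this cocycle.

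If $\omega$ and $\omega'$ agree at all times $n\geq0$, Lemma~\ref{lem:linear} gives the \emph{stable holonomy} $H^s_{\omega,\omega'}\in\GL(V)$. If they agree at all times $n\leq0$, it gives the \emph{unstable holonomy} $H^u_{\omega,\omega'}$. By the two lemmas, $B$ is continuous on $\Sigma$, and the holonomies are continuous functions of the pair. By~\eqref{eq:cauchy},
\begin{equation}\label{eq:nearid}
\|H^s_{\omega,\omega'}-I\|\leq Ce^{-16\delta m}\quad\text{if }\omega_n=\omega'_n\text{ for all }n\geq-m,
\end{equation}
and symmetrically for $H^u$.

\subsection{Homoclinic loops}

Fix a chart $*$. A \emph{closed word} is a finite sequence of charts $w=(w_0,\dots,w_{l-1})$ with $w_0=*$, such that its consecutive pairs and $(w_{l-1},*)$ are edges. Its length is $|w|=l$. Closed words can be concatenated. Given closed words $a$ and $w$, put
$$
\bp=\cdots aa\,.\,aa\cdots,\qquad\bz_w=\cdots aa\,.\,w\,aa\cdots,
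$$
where time zero follows the dot. The point $p=x_\bp$ is periodic, and the orbit of $z_w=x_{\bz_w}$ converges to that of $p$ in both directions. The \emph{loop matrix} of $w$ is
$$
\psi_w=H^s_{\sigma^l\bz_w,\,\bp}\;B^l(\bz_w)\;H^u_{\bp,\,\bz_w}\in\GL(V).
$$
Only finitely many edges are involved. So $\psi_w$ depends continuously on the table, on the open set where $a$ and $w$ are closed words.

\begin{defn}
For a billiard, a finite or infinite sequence of closed words $w_1,w_2,\dots$ is \emph{separated} (relative to $a$) if there are times $0<j_i\leq|w_i|$ with the following property. The point $\pi_1f^{j_i}z_{w_i}$ is not in the closure of the set formed by the reflection points of the orbits of $p,z_{w_1},\dots,z_{w_{i-1}}$ and by the points $\pi_1f^nz_{w_i}$, $n\neq j_i$.
\end{defn}

For a finite sequence this is an open condition on the table, by Lemma~\ref{lem:shadow}(1).

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:open}}\label{sec:proof}

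A \emph{coding} of a measure $\mu$ is a measurable map $x\mapsto\omega(x)\in\Sigma$, defined almost everywhere, with $\omega(fx)=\sigma\omega(x)$ and $x_{\omega(x)}=x$.

\begin{theorem}\label{thm:criterion}
Let $f$ be as in section~\ref{sec:charts}. Let $\mu$ be ergodic, satisfy \textup{(H1)--(H3)}, and have a positive exponent of multiplicity $k$. Then there are a type with $\dim V=k$, a coding of $\mu$, and a chart $*$ with $\mu\{\omega_0=*\}>0$, such that the following holds. For each closed word $a$, all the loop matrices $\psi_w$ preserve one probability measure on $\Pp(V)$.
\end{theorem}

\begin{proposition}\label{prop:separated}
Let $\mu$ be an ergodic measure of a table in $\BB$ that satisfies \textup{(H4)} and has a coding with $\mu\{\omega_0=*\}>0$. Then for each closed word $a$ there is an infinite separated sequence.
\end{proposition}

\begin{theorem}\label{thm:generic}
There is a residual set $\RR\subset\BB$ such that the following holds for every $\phi\in\RR$, every type with $\dim V\geq2$, every chart $*$ and every closed word $a$. The loop matrices of an infinite separated sequence have no common invariant probability measure on $\Pp(V)$.
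\end{theorem}

Let $\phi\in\RR$, and let $\mu$ be one of the measures of Lemma~\ref{lem:measures}. Suppose that a positive exponent of $\mu$ is multiple, and apply Theorem~\ref{thm:criterion}. Closed words exist by Poincar\'e recurrence, so we may fix one, $a$. Proposition~\ref{prop:separated} provides an infinite separated sequence, and its loop matrices preserve a probability measure. This contradicts Theorem~\ref{thm:generic}.

Hence the positive exponents are simple. So are the negative ones, since $f$ is symplectic. The ergodic components of Lemma~\ref{lem:measures} exhaust the Liouville measure, so Theorems~\ref{thm:main} and~\ref{thm:open} follow. \qed

\section{Proof of Theorem~\ref{thm:criterion}}\label{sec:criterion}

Let $\lambda>0$ be the exponent in the statement, and let $E_x$ be its Oseledets space. We call a point \emph{typical} if the Oseledets theorem holds at it with the spectrum of $\mu$.

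\subsection{Lyapunov charts}

Choose a rational $\delta$ such that $25\delta$ is less than every gap between the exponents of $\mu$ and zero, and between any two distinct exponents. Choose a rational $\chi$ with $|\chi-\lambda|<\delta/2$. Let the dimensions of $V^+,V,V^0,V^s$ be the numbers of exponents that are larger than $\lambda$, equal to $\lambda$, in $(0,\lambda)$, and negative. Take $R$ large. This defines the type.

\begin{lemma}\label{lem:coding}
There are a coding of $\mu$ and a measurable function $\ell\geq1$, with $\ell(f^nx)\leq\ell(x)e^{\delta|n|}$, such that the chart $\Phi=\omega_0(x)$ has the following property. The set $\Phi(\Bb)$ contains the ball of radius $1/\ell(x)$ about each point of $\Phi(\frac12\Bb)$.
\end{lemma}

\begin{proof}
The Oseledets--Pesin reduction~\cite[Supplement]{KH} gives linear maps $\Gamma(x)\colon\Rr^{2d}\to T_x\hat M$ with $\|\Gamma\|\leq1$ and with $\|\Gamma^{-1}\|$ subexponential along orbits. They make $\Gamma(fx)^{-1}Df(x)\Gamma(x)$ block diagonal, with rates within $\delta/8$ of the exponents.

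Let $\varepsilon'>0$ be small. By (H1) and the tempering lemma, there is a measurable function $r$ with
$$
0<r(x)\leq\varepsilon'\rho(x)^2\|\Gamma(fx)^{-1}\|^{-1},\qquad e^{-\delta/8}\leq r(fx)/r(x)\leq e^{\delta/8}.
$$
Put $\Phi_x(v)=\exp_x(r(x)\Gamma(x)v)$. The map $\Phi_{fx}^{-1}f\Phi_x$ fixes the origin, its linear part is a model, and its second derivative on $2\Bb$ is $O(\varepsilon')$.

Now choose measurably a chart $\omega_0(x)$ from the countable family, with $\Phi_x^{-1}\omega_0(x)$ very close to the identity in $C^2$. Put $\omega_n(x)=\omega_0(f^nx)$. This is a path, and $x_{\omega(x)}=x$ by uniqueness in Lemma~\ref{lem:shadow}. The function
$$
\ell(x)=C\sup_ne^{-\delta|n|}\,\|\Gamma(f^nx)^{-1}\|/r(f^nx)
$$
is finite and has the required properties.
\end{proof}

Fix a chart $*=\Phi$ with $\mu\{\omega_0=*\}>0$.

\subsection{Invariance along stable manifolds}

Let $y,y'$ be typical. We say that $u\in E_y$ and $u'\in E_{y'}$ are \emph{$s$-related} if
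\begin{equation}\label{eq:related}
\limsup_{n\to\infty}\frac1n\log|Df^nu-Df^nu'|<\lambda .
\end{equation}
A vector $u$ is $s$-related to at most one vector of $E_{y'}$. The relation is linear, transitive and invariant under $Df$, and it does not involve charts. We define \emph{$u$-related} vectors in the same way, with $f^{-1}$ and $-\lambda$.

The projective cocycle has an invariant probability measure that projects to $\mu$. Its disintegration is a measurable family of probability measures $m_y$ on $\Pp(E_y)$, with $Df(y)_*m_y=m_{fy}$. We fix such a family, and use the following invariance principle.

\begin{theorem}[Ledrappier~\cite{L}; see also~{\cite[Theorem~B]{AV2}}]\label{thm:ledrappier}
Let $g$ be an invertible ergodic transformation of a standard probability space. Let $\xi$ be a measurable partition such that $g(\xi(y))\subset\xi(gy)$ and $\bigvee_{n\geq0}g^n\xi$ is the partition into points. Let $\tilde B$ be a measurable $\GL(k,\Rr)$-valued function that is constant on the atoms of $\xi$, has $\log\|\tilde B^{\pm1}\|$ integrable, and has a single Lyapunov exponent. Then every measurable family of probability measures on $\Pp(\Rr^k)$ with $\tilde B(y)_*m_y=m_{gy}$ is constant on the atoms of $\xi$, outside a null set.
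\end{theorem}

\begin{proposition}\label{prop:invariance}
There is an invariant set $G$ of typical points, of full measure, with the following property. If $y,y'\in G$ and $\dist(f^ny,f^ny')=O(e^{-2\delta n})$ as $n\to+\infty$, then the $s$-relation is an isomorphism $E_y\to E_{y'}$ that sends $m_y$ to $m_{y'}$. The same holds for $f^{-1}$ and the $u$-relation.
\end{proposition}

\begin{proof}
\emph{Step 1: a partition.} We follow the construction of Ledrappier and Strelcyn~\cite{LS}. Take a compact set $\Lambda\subset\{\omega_0=*\}$ of typical points, of positive measure, on which $\omega$ is continuous and $\ell$ is bounded. For $x\in\Lambda$, let $D_r(x)$ be the image under $\Phi$ of the part of $D(\omega(x))$ over the closed ball of radius $r$. By Lemmas~\ref{lem:shadow}(3) and~\ref{lem:coding}, there is $c_0>0$ such that
\begin{equation}\label{eq:local}
\begin{gathered}
y\in D_{1/2}(x)\ \text{ and }\ \dist(f^ny,f^ny')\leq c_0e^{-\delta n}\text{ for all }n\geq0\\
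\Longrightarrow\quad y'\in D_1(x).
\end{gathered}
\end{equation}
It follows that two of the graphs $D_{1/2}(x)$ are equal or disjoint. Indeed, the set over which they agree is closed, and it is open by~\eqref{eq:local}.

For $y\in\Phi(\Bb)$, let $|y|_s$ be the norm of the $V^s$-component of $\Phi^{-1}(y)$. The sum
$$
\sum_{n\geq0}\mu\{y\in\Phi(\Bb)\colon\bigl||y|_s-r\bigr|<e^{-\delta n}\}
$$
has finite integral in $r$. Fix $r\in(1/4,1/2)$ for which it is finite. By the Borel--Cantelli lemma, for almost every $y$ and all large $n$,
\begin{equation}\label{eq:BC}
f^ny\in\Phi(\Bb)\quad\Longrightarrow\quad\bigl||f^ny|_s-r\bigr|\geq e^{-\delta n}.
\end{equation}

Call the sets $D_r(x)$, $x\in\Lambda$, \emph{discs}. Their union $X$ is compact and contains $\Lambda$. Let $g$ be the first return map to $X$. Put $y,y'\in X$ in the same atom of $\xi$ if, for every $n\geq0$, the points $f^ny$ and $f^ny'$ are both outside $X$ or both in one disc.

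The partition $\xi$ is measurable, the return time is constant on its atoms, and $g(\xi(y))\subset\xi(gy)$. Discs are contracted uniformly, so $\bigvee_{n\geq0}g^n\xi$ is the partition into points. Suppose that $y$ and $y'$ satisfy~\eqref{eq:BC} and $\dist(f^ny,f^ny')=O(e^{-2\delta n})$. By~\eqref{eq:local} and~\eqref{eq:BC}, for all large $n$, if one of $f^ny$, $f^ny'$ lies in a disc then the other lies in the same disc. Hence
\begin{equation}\label{eq:eventually}
f^ny'\in\xi(f^ny)\quad\text{for all large $n$ with }f^ny\in X .
\end{equation}

\emph{Step 2: bounded frames.} For typical $y$, let $F_y$ and $F^-_y$ be the sums of the Oseledets spaces with exponents $\leq\lambda$ and $<\lambda$. We identify $E_y$ with $Q_y=F_y/F_y^-$ and give it the quotient norm. The cocycle on $Q$ has the single exponent $\lambda$. Its norm and that of its inverse are bounded by those of $Df$ and $Df^{-1}$. Adding vectors of $F^-$ to $u$ or $u'$ does not affect~\eqref{eq:related}.

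Let $y\in D_r(x)$ be typical, with $x\in\Lambda$. Define an admissible sequence $\bA'$ as follows. For $n\geq0$, take the derivatives along the orbit of $y$ in the charts $\omega_n(x)$. For $n<0$, take the matrices of $\bA(\omega(x))$.

The charts have bounded derivatives. So Lemma~\ref{lem:linear}(1) shows that $D\Phi$ maps $E'_0\oplus E'^-_0$ into $F_y$ and $E'^-_0$ into $F_y^-$. These maps are onto, by comparing dimensions. Thus $Q_y$ is identified with $E_0'$, with distortion bounded independently of $x$ and $y$.

Lemma~\ref{lem:linear}(3) now gives an isomorphism $Q_x\to Q_y$ that is uniformly bounded together with its inverse. If $u_n$ and $u_n'$ are the corresponding solutions, along orbits $v_n$ and $v_n'$, then
\begin{equation}\label{eq:ambient}
|Df^nu-Df^nu'|\leq C|u_n-u_n'|+C|v_n-v_n'|\,|u_n'|=O(e^{(\chi-10\delta)n}).
\end{equation}
So this isomorphism is the $s$-relation.

For each disc, select measurably a point $x\in\Lambda$ that defines it, and an orthonormal basis of $Q_x$. Transport the basis to the typical points of the disc by the $s$-relation. We obtain frames of $Q$ over $X$ with uniformly bounded distortion.

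\emph{Step 3: conclusion.} Let $\tilde B(y)$ be the matrix of $Dg(y)\colon Q_y\to Q_{gy}$ in these frames. It is constant on the atoms of $\xi$, because the $s$-relation is transitive and invariant. It has a single exponent. Moreover $\log\|\tilde B^{\pm1}\|$ is integrable, by (H1) and Kac's formula, since the frames are bounded.

By Theorem~\ref{thm:ledrappier}, outside a null set the $s$-relation sends $m_y$ to $m_{y'}$ whenever $y'\in\xi(y)$. Remove from $\hat M$ all the iterates of the null sets met so far, and the points that do not return to $X$ infinitely often. The first claim then follows from~\eqref{eq:eventually} and invariance.

The argument did not use the sign of $\lambda$. So it applies to $f^{-1}$, with the graphs of backward orbits and the same family $m_y$. Intersect the two resulting sets.
\end{proof}

\subsection{Extension to homoclinic orbits}

Apply (H3) to the complement of $G$. We obtain coded points $x,x'$ with $\omega_0(x)=\omega_0(x')=*$ such that
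$$
W^u(f^ix)\cap W^s(f^jx')\subset G\qquad\text{for all }i,j\in\Zz .
$$
Let $\Sigma_0$ be the set of paths that agree with a shift of $\omega(x)$ in the far past and with a shift of $\omega(x')$ in the far future. By Lemma~\ref{lem:shadow}, $x_\omega\in G$ for all $\omega\in\Sigma_0$. Note that $\omega$ need not be the code of $x_\omega$.

Let $\omega\in\Sigma_0$. The vectors of $E(\omega)$, viewed as tangent vectors at $x_\omega$, have forward exponent at most $\chi+2\delta$ and backward exponent at most $-\chi+2\delta$. So they lie in $E_{x_\omega}$, and they fill it by dimension. Hence $m_{x_\omega}$ defines a probability measure $\nu_\omega$ on $\Pp(V)$. As in~\eqref{eq:ambient}, the stable and unstable holonomies are the $s$-relation and the $u$-relation. Proposition~\ref{prop:invariance} therefore gives
\begin{equation}\label{eq:nu}
B(\omega)_*\nu_\omega=\nu_{\sigma\omega},\qquad
(H^s_{\omega,\omega'})_*\nu_\omega=\nu_{\omega'},\qquad
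(H^u_{\omega,\omega'})_*\nu_\omega=\nu_{\omega'},
\end{equation}
for all paths in $\Sigma_0$ for which the holonomy in question is defined.

Suppose $\omega,\omega'\in\Sigma_0$ agree on $[-m,m]$. The path with the past of $\omega$ and the future of $\omega'$ is again in $\Sigma_0$. By~\eqref{eq:nearid} and~\eqref{eq:nu}, $\nu_{\omega'}$ is the image of $\nu_\omega$ under a matrix $I+O(e^{-16\delta m})$. So $\omega\mapsto\nu_\omega$ is uniformly continuous for the weak topology, and it extends continuously to the closure of $\Sigma_0$.

This closure contains every path in which $*$ occurs infinitely often in both directions. Indeed, one can cut such a path at two distant occurrences of $*$ and attach the past of $\omega(x)$ and the future of $\omega(x')$. If two such paths share their past, or their future, we can cut both at the same place on that side. Since $B$ and the holonomies are continuous, \eqref{eq:nu} passes to these paths. Applying it to the three factors of $\psi_w$ gives $(\psi_w)_*\nu_\bp=\nu_\bp$ for every closed word $w$. \qed

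\section{Perturbing the homoclinic loops}\label{sec:perturb}

\subsection{Proof of Proposition~\ref{prop:separated}}

We choose the words one at a time. Let $Z\subset S$ be the set of reflection points of the orbit of $p$ and of the loops already chosen. It is countable. It is compact, because the reflection points of a loop accumulate only at those of $p$.

Almost every $x$ has a code in which $*$ occurs infinitely often in both directions. Cut this code at a distant negative and a distant positive occurrence. This gives a closed word $b$ and a time $0<j<|b|$ such that $f^jz_b$ is as close to $x$ as we wish, by Lemma~\ref{lem:shadow}(2).

By (H4), $\pi_1x\notin Z$ for almost every $x$. So there is a closed word $c$ whose loop has a reflection point outside $Z$. We add all the reflection points of this loop to $Z$.

Next fix $n_0$ with $c_\phi n_0c_1^2>1$. By (H4) and the same construction, there are $b$ and $j$ such that $y=f^jz_b$ satisfies
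\begin{equation}\label{eq:three}
\cos\theta(y)>c_1,\qquad\pi_1y\notin Z,\qquad\pi_1f^ny\neq\pi_1y\quad\text{for }0<|n|\leq n_0 .
\end{equation}
The set $\mathcal I=\{n\colon\pi_1f^ny=\pi_1y\}$ is finite. The remaining reflection points of the loop stay at a positive distance from $\pi_1y$. It suffices to modify $b$ so that $\mathcal I=\{0\}$.

Replace $b$ by $ba^mc$, and let $y_m$ be the point at time $j$ of the new loop. As $m\to\infty$ we have $y_m\to y$. The orbit of $y_m$ is uniformly close to that of $y$ up to the middle of the block $a^m$, and to that of $z_c$ afterwards. So, for large $m$, the point $y_m$ satisfies~\eqref{eq:three}, and $\pi_1f^ny_m=\pi_1y_m$ is possible only for $n\in\mathcal I$. Also $y_m\neq y$, because the orbit of $y_m$ leaves a fixed neighbourhood of the orbit of $p$ at a time when that of $y$ is inside it.

Suppose $\pi_1f^ny_m=\pi_1y_m$ for some positive $n\in\mathcal I$ and infinitely many $m$. The normalized differences $y_m-y$ converge along a subsequence to a tangent vector $u\neq0$ at $y$. The paths of $y_m$ and $y$ have the same past, so $Df^{-i}u\to0$ by Lemma~\ref{lem:shadow}(3). The assumed equalities give $\delta q_n=\delta q_0$. Since $n>n_0$ and $\delta q_0\neq0$, this contradicts Lemma~\ref{lem:mono}.

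Thus for large $m$ the word $b'=ba^mc$ satisfies~\eqref{eq:three}, and its set $\mathcal I$ has no positive element. Repeat the argument with time reversed, replacing $b'$ by $ca^{m'}b'$. This removes the negative elements and creates no new ones. The resulting word extends the separated sequence. \qed

\subsection{The variation of a loop matrix}

Fix closed words $a,w$ and a time $0<j\leq|w|$. Let $E_j^+\oplus E_j\oplus E_j^-$ be the splitting of $\bA(\bz_w)$ at time $j$. Let $\Pi^+$ and $\Pi$ be the projections onto its first two summands, and put
$$
\Theta=B^j(\bz_w)\,H^u_{\bp,\bz_w}\colon V\to E_j .
$$

\begin{lemma}\label{lem:variation}
Suppose a perturbation leaves $\bA(\bp)$ unchanged, and changes $\bA(\bz_w)$ only by replacing $A_{j-1}$ with $S_tA_{j-1}$, where $S_t=I+tY+O(t^2)$. Then the new loop matrix is
$$
\psi_w(t)=\psi_w\bigl(I+t\,\Theta^{-1}\Pi Y\Theta+O(t^2)\bigr).
$$
\end{lemma}

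\begin{proof}
A perturbed solution agrees for $n<j$ with the unperturbed solution through some vector $u$ at time $j$. For $n\geq j$ it agrees with the unperturbed solution through $S_tu$. By the growth rates in Lemma~\ref{lem:linear}(1), it lies in the perturbed middle bundle exactly when $u\in E_j^+\oplus E_j$ and $S_tu\in E_j\oplus E_j^-$.

Write $u=e^++e$ accordingly. The equation $\Pi^+S_tu=0$ determines $e^+=O(t)|e|$, and then
$$
e':=\Pi S_tu=e+t\,\Pi Ye+O(t^2)|e| .
$$
At time $-n$ the perturbed solution differs from the unperturbed one through $e$ by $O(e^{-(\chi+19\delta)n})$. At time $n$ it differs from the unperturbed one through $e'$ by $O(e^{(\chi-19\delta)n})$. The characterization of the holonomies in Lemma~\ref{lem:linear} gives $\psi_w(t)\Theta^{-1}e=\psi_w\Theta^{-1}e'$.
\end{proof}

We apply this to the shear $Y_\eta$ of~\eqref{eq:Y}, identifying $\Rr^{2d}$ with the tangent space at $f^jz_w$ through the chart. Then
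\begin{equation}\label{eq:rankone}
\begin{gathered}
X_\eta:=\Theta^{-1}\Pi Y_\eta\Theta=\beta_\eta(\cdot)\,\alpha_\eta,\\
\alpha_\eta=\Theta^{-1}\Pi(0,\eta),\qquad\beta_\eta(u)=\langle J(\Theta u),\eta\rangle .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:onto}
The linear maps $\eta\mapsto\alpha_\eta\in V$ and $\eta\mapsto\beta_\eta\in V^*$ are onto.
\end{lemma}

\begin{proof}
The solutions that decay in the future form a $d$-dimensional subspace of $E_j^-\subset\ker\Pi$. By Lemma~\ref{lem:mono}, this subspace is complementary to the vertical space. So $\Pi$ maps the vertical space onto $E_j$.

The solutions in $E_j$ decay in the past. By Lemma~\ref{lem:mono} again, $J$ is injective on $E_j$. So $\eta\mapsto\beta_\eta$ is onto.
\end{proof}

\subsection{Invariant structures}

Let $k=\dim V\geq2$. We use the following countable list of pairs $(U,\CC)$, where $U$ is a representation of $\GL(V)$ and $\CC\subset U\setminus\{0\}$ is a cone whose image in $\Pp(U)$ is compact.
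\begin{enumerate}
\item[(a)] $U=\Sym^2V^*$, and $\CC$ consists of the nonzero positive semidefinite forms.
\item[(b)] $U=\Sym^N(\bigwedge^eV)$ with $N\geq1$ and $0<e<k$, and $\CC$ consists of the products of $N$ nonzero decomposable $e$-vectors.
\end{enumerate}

\begin{lemma}\label{lem:structures}
\begin{enumerate}
\item The elements of $\GL(V)$ that preserve a given probability measure on $\Pp(V)$ have a common eigenvector in $\CC$, for some pair $(U,\CC)$.
\item For $P\in\CC$, let $\mathfrak g_P$ be the Lie algebra of the stabilizer of the line $\Rr P$. Either $\mathfrak g_P$ has no element of rank one, or it preserves a subspace $V_P$ with $0\neq V_P\neq V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is Furstenberg's argument~\cite{F}. Suppose first that the measure gives no mass to any proper projective subspace. Then its stabilizer is compact modulo scalars, so it preserves an inner product up to scale. Otherwise consider the proper subspaces of positive mass and least dimension. Finitely many of them have maximal mass, and the stabilizer permutes these. The product of their Pl\"ucker vectors is a common eigenvector.

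(2) In case (b), unique factorization shows that the stabilizer permutes the subspaces that define $P$. So its identity component preserves each of them. In case (a), if $P$ is degenerate, take $V_P=\ker P$. If $P$ is definite and $X=\beta(\cdot)\alpha\in\mathfrak g_P$, then
$$
\beta(u)P(\alpha,u)=c\,P(u,u)
$$
for some constant $c$ and all $u$. Taking $0\neq u\in\ker\beta$ gives $c=0$, and then $X=0$.
\end{proof}

\begin{lemma}\label{lem:break}
Let $w_1,\dots,w_i$ be separated for a table $\phi$, and let $\mathcal P\subset\CC$ be finite. There are tables arbitrarily close to $\phi$ for which $\psi_{w_1},\dots,\psi_{w_{i-1}}$ are unchanged and no element of $\mathcal P$ is an eigenvector of $\psi_{w_i}$.
\end{lemma}

\begin{proof}
Use~\eqref{eq:rankone} with $w=w_i$ and $j=j_i$. By Lemma~\ref{lem:onto}, we can choose $\eta$ outside finitely many proper subspaces so that $\alpha_\eta$ and $\beta_\eta$ are nonzero and, whenever $V_P$ is defined for $P\in\mathcal P$,
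$$
\alpha_\eta\notin V_P,\qquad\beta_\eta|V_P\neq0 .
$$
Then $X_\eta\notin\mathfrak g_P$ for all $P\in\mathcal P$, by Lemma~\ref{lem:structures}(2).

Apply Lemma~\ref{lem:shear} at $f^{j_i}z_{w_i}$. By separation, we can choose the support of the perturbation to avoid every other reflection point of the orbits of $p,z_{w_1},\dots,z_{w_i}$. So these orbits and the earlier loop matrices do not change, and Lemma~\ref{lem:variation} applies with $Y=Y_\eta$.

Suppose $\psi_{w_i}(t)$ fixed the line $\Rr P$ for a sequence of nonzero $t\to0$. Then so would $\psi_{w_i}$, and so would $\psi_{w_i}^{-1}\psi_{w_i}(t)=I+tX_\eta+O(t^2)$. This would give $X_\eta\in\mathfrak g_P$. Hence every small $t\neq0$ has the required property.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}

Fix a type with $\dim V\geq2$ and a pair $(U,\CC)$, and put $n=\dim U$. Fix finite sequences of charts $a,w_1,\dots,w_n$ that begin with the same chart. There are countably many such data.

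Let $\UU\subset\BB$ be the open set of tables for which these sequences are closed words and $w_1,\dots,w_n$ is separated. Let $\UU'\subset\UU$ be the set where $\psi_{w_1},\dots,\psi_{w_n}$ have a common eigenvector in $\CC$. It is closed in $\UU$, by continuity of the loop matrices and compactness of the image of $\CC$ in $\Pp(U)$. We claim that it has empty interior.

The matrices $\psi_{w_1},\dots,\psi_{w_i}$ have finitely many nonzero real joint eigenspaces $W\subset U$. Let $s_i$ be the largest dimension of $\operatorname{span}(\CC\cap W)$ among them, with $s_i=0$ if there are none. For $i=0$ take $W=U$, so that $s_0\leq n$.

Suppose $s_{i-1}>0$. Choose a vector $P_W\in\CC\cap W$ in each joint eigenspace of the first $i-1$ matrices that meets $\CC$. Apply Lemma~\ref{lem:break} to these vectors. After the perturbation, each joint eigenspace $W'$ of the first $i$ matrices lies in some $W$, and it does not contain $P_W$. So if $W$ meets $\CC$, then $\operatorname{span}(\CC\cap W')$ is a proper subspace of $\operatorname{span}(\CC\cap W)$. Hence $s_i<s_{i-1}$.

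After at most $n$ arbitrarily small perturbations within $\UU$ we reach $s_n=0$. This proves the claim.

Each $\UU'$ is therefore nowhere dense in $\BB$. Let $\RR$ be the complement of their union over all the data. Suppose the loop matrices of an infinite separated sequence preserve a probability measure. By Lemma~\ref{lem:structures}(1), they have a common eigenvector in some cone $\CC$. The first $\dim U$ words then show that the table lies in one of the sets $\UU'$, and so not in $\RR$. \qed

\section{Proof of Theorem~\ref{thm:geo}}\label{sec:geo}

Let the manifold have dimension $d+1$. We regard all geodesic flows as flows on the bundle of oriented tangent directions, which does not depend on the metric. Theorem~\ref{thm:criterion} was proved for a general map $f$. So we must construct a return map that satisfies its hypotheses, and provide the analogues of Proposition~\ref{prop:separated} and Lemma~\ref{lem:break}.

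\subsection{The return map}

Fix a negatively curved metric and a small rational $\tau_0>0$. Let $\hat M$ be a finite union of disjoint closed $2d$-discs transverse to the flow. We require that every orbit segment of length $\tau_0$ meets one of the concentric open discs of half the radius, and that no segment of length $2\tau_0$ meets the same disc twice. These conditions are stable under perturbation of the discs and of the metric. So the discs can be taken from a fixed countable family. We define edges by the Poincar\'e maps between two discs with flight time less than $2\tau_0$.

An equilibrium state induces a finite transverse measure on $\hat M$. Give each disc a coordinate $y$ in the unit ball. By Fubini's theorem, $\log\bigl||y|-r\bigr|$ is integrable for Lebesgue-almost every $r\in(1/2,1)$; compare~\cite{LiS}. Fix such an $r$. Let $f$ be the first return map to the discs $|y|<r$, and let $\mu$ be the normalized transverse measure on them. An orbit crosses $\hat M$ a bounded number of times between returns, so (H1) holds. Condition (H2) holds because the flow is Anosov. The nonzero exponents of the flow are those of $f$ divided by the mean return time.

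On the universal cover, the equilibrium state is equivalent to a product $\nu^-\times\nu^+\times dt$, in the coordinates given by the two endpoints of a geodesic and time. The measures $\nu^\pm$ are quasi-invariant under deck transformations~\cite{PPS}. The flow saturation of a $\mu$-null set is null. Hence, for $\nu^-\times\nu^+$-almost every $(\zeta^-,\zeta^+)$, no geodesic from $\zeta^-$ to a translate of $\zeta^+$ meets it. This is (H3), so Theorem~\ref{thm:criterion} applies.

\subsection{Separated loops}

Call a sequence of closed words \emph{separated} if the following holds for each $i$. The geodesic of $z_{w_i}$ contains a short arc, strictly inside one of the flights of the word $w_i$, whose midpoint has a neighbourhood that meets neither the rest of this geodesic nor the geodesics of $p,z_{w_1},\dots,z_{w_{i-1}}$. For a finite sequence this is an open condition on the metric.

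Infinite separated sequences exist. The orbits of $p$ and of finitely many loops, together with their reverses, form a compact null set. Cutting the code of a point outside this set gives a closed word whose geodesic is different from all the earlier ones, even up to orientation.

Distinct geodesics are never tangent. A nonperiodic geodesic is never tangent to itself, since it cannot reverse its direction. Also, the ends of all the loops converge to the closed geodesic of $p$. So a compact arc of the new geodesic that is disjoint from this closed geodesic contains only finitely many crossings. Any other interior point of the arc will do.

\subsection{Perturbing the metric}

Use Fermi coordinates $(s,y)$ along the arc, with its midpoint at the origin. Put
$$
g_t=g+t\,h(s)\,b(y)\,\langle y,\eta\rangle^2\,ds^2 .
$$
Here $b$ is a cutoff equal to one near $y=0$, and $h\geq0$ is a bump function of integral one. Both have small support. The $1$-jet of the metric along the arc does not change, so neither do the geodesics under consideration. The Jacobi equation along the arc acquires the term $t\,h(s)\langle J,\eta\rangle\eta$.

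Thus Lemma~\ref{lem:variation} applies, with a matrix $Y$ that depends on $h$. As $h$ concentrates at $s=0$, this matrix converges to the shear $Y_\eta$ of~\eqref{eq:Y}, transported to the next chart by the linearized flow.

In negative curvature, $\langle J,J'\rangle$ is strictly increasing along nonzero normal Jacobi fields. So stable and unstable vectors are never vertical, and Lemma~\ref{lem:onto} holds. Choose $\eta$ as in the proof of Lemma~\ref{lem:break}. The finitely many conditions $X\notin\mathfrak g_P$ are open, so they also hold for $X=\Theta^{-1}\Pi Y\Theta$ when $h$ is sufficiently concentrated. This proves Lemma~\ref{lem:break} for metrics.

The proof of Theorem~\ref{thm:generic} now applies, with $\hat M$ and $\tau_0$ added to the countable data. The resulting residual set does not depend on $r$ or on the potential. The argument of section~\ref{sec:proof} then gives Theorem~\ref{thm:geo}. \qed

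\end{document}
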